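# Asymptotic self-similarity of large solutions to the Einstein–Vlasov system on closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the late-time behaviour of the massive Einstein–Vlasov system in $2+1$ dimensions, on a closed surface $\Sigma$, without smallness or symmetry assumptions. Every solution whose total rest mass exceeds $2\pi\chi(\Sigma)$ converges smoothly, after rescaling and in one time direction, to a Lorentzian cone over a surface of curvature at least $-1$. The momenta decay like $t^{-1}$, the energy density decays like $t^{-2}$, and the distribution function scatters. The rates and the mass threshold are sharp. The proof uses convex Cauchy surfaces to construct a momentum weight which is monotone along the exact geodesic flow.

## 1. Introduction

### 1.1. Attractors for the Einstein flow

A basic question in mathematical cosmology is whether an expanding, spatially compact solution of the Einstein equations becomes self-similar. The programme of Fischer–Moncrief [18] and Anderson [1] predicts that its non-collapsing part approaches a Lorentzian cone $-dt^2+t^2h_\infty$.

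Near the Milne model this is known in vacuum [3] and with collisionless matter [2]. For large data, the convergence theorems of Anderson [1] and Lott [23] assume a scale-invariant curvature bound. Moncrief and Mondal [25] obtained a monotone quantity in the presence of matter, but it is too weak to imply convergence.

### 1.2. The Einstein–Vlasov system in 2+1 dimensions

Let $(M,g)$ be a three-dimensional spacetime, and let $f\ge0$ be a function on the bundle $\mathcal P$ of future unit timelike vectors. The system is
$$
\mathrm{Ric}-\tfrac12Rg=T:=\int_{\mathcal P_x}f\,\mathbf p\otimes\mathbf p\,\frac{dp}{p^0},\qquad f\text{ is constant along the geodesic flow}.\tag{1.1}
$$
Its vacuum solutions on closed surfaces are flat. They were described by Mess [24] and by Andersson–Moncrief–Tromba [4].

With matter there are infinitely many degrees of freedom. The closest earlier work is that of Fajman [15, 16], who proved future completeness and determined the asymptotics for data near homogeneous and isotropic models. To our knowledge, the asymptotics of large solutions without symmetry have remained open. One must exclude both collapse of the rescaled geometry and gravitationally bound clusters of particles.

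### 1.3. The main result

**Theorem 1.1 (Main theorem, rough version).** *Take smooth initial data for (1.1) on a closed oriented surface $\Sigma$, with compact momentum support and total rest mass $\mathfrak m>2\pi\chi(\Sigma)$. In one time direction, the maximal development is causally geodesically complete and converges smoothly, after rescaling, to a Lorentzian cone.*

The hypothesis holds for all data in genus at least two, and for all non-vacuum data on the torus. Theorem 2.1 gives the full statement and shows that the hypothesis is necessary.

### 1.4. Convex Cauchy surfaces and technical aspects

*1.4.1. Momentum weights.* In the vector field method for transport equations, bounds on weights conserved by the flat flow give decay of components of the momentum [8, 17]. For large data there is no flat flow to perturb. We construct instead a weight which is non-increasing along the true geodesics.

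*1.4.2. The sign of the curvature.* In three dimensions, positivity of $T$ gives every timelike sectional curvature the attractive sign. Consequences of this sign for complete spacetimes were studied in [14, 19]. Convex Cauchy surfaces are a standard tool in constant curvature [6, 24].

*1.4.3. Tools from geometric analysis.* We use the following ideas from other settings:

- the equation for the convex envelope [26] and comparison with cones [13];
- the regularizations of Greene–Wu [21] and Lasry–Lions [22];
- Cauchy horospheres [20];
- Cabré's form of the Alexandrov–Bakelman–Pucci (ABP) argument [9];
- a Lorentzian isoperimetric inequality in the spirit of [5, 10];
- Jacobi fields to estimate derivatives of $f$, as in [27].

The versions we need are proved below.

## 2. Strategy of the proof and outline of the paper

### 2.1. The Cauchy problem and initial data

Let $\Sigma$ be a closed, connected, oriented surface. Initial data consist of a metric $h_0$, a symmetric tensor $k_0$ and a compactly supported function $f_0\ge0$ on $T\Sigma$, all smooth and satisfying the constraints.

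We use the standard local theory [11, 12, 28]. There is a maximal globally hyperbolic development $(M,g,f)$, into which every development embeds. It is also the maximal development of the data induced on any of its smooth spacelike Cauchy surfaces. We call such surfaces *slices* and denote the initial one by $\Sigma_0$.

On a slice with future unit normal $n$, set $k(X,Y)=g(\nabla_Xn,Y)$. We also regard $k$ as an endomorphism. Write $\mathbf p=p^0n+p$ and
$$
\rho=\int fp^0\,dp,\qquad j=\int fp\,dp,\qquad \Pi=\int f\,\frac{p\otimes p}{p^0}\,dp .
$$
The rest mass $\mathfrak m=\iint f\,dp\,dA$ does not depend on the slice. Put
$$
\mu:=\mathfrak m-2\pi\chi(\Sigma).
$$
For a symmetric endomorphism $B$, let $\det_+B=\det B$ if $B$ is positive definite, and $\det_+B=0$ otherwise. This function is continuous and non-decreasing.

### 2.2. Detailed statement of the main theorem

**Theorem 2.1 (Main theorem, complete version).** *Assume $\mu>0$. For one of the two time orientations of $M$, the following hold.*

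1. *$M$ is future causally geodesically complete, and every timelike geodesic is past incomplete.*

2. *The future of some slice is $[t_0,\infty)\times\Sigma$, with $t_0>0$ and $g=-dt^2+h_t$. Identify the tangent planes of these slices by parallel transport along $\partial_t$. Then*
$$
h_t=t^2\,\tilde h(1/t),\qquad f(t,y,p)=F(1/t,y,tp).
$$
*Here the Riemannian metrics $\tilde h(\vartheta)$ and the compactly supported function $F(\vartheta,y,z)$ are smooth for $\vartheta\in[0,1/t_0]$, including at $\vartheta=0$.*

3. *The metric $h_\infty=\tilde h(0)$ has area $\mu$ and Gauss curvature $-1+\rho_\infty$, where $\rho_\infty=\int F(0,\cdot,z)\,dz$. Uniformly on $\Sigma$,*
$$
\sup_{\operatorname{supp}f}|p|=O(t^{-1}),\quad \rho=\frac{\rho_\infty}{t^2}+O(t^{-3}),\quad j=O(t^{-3}),\quad \Pi=O(t^{-4}),\quad k=\frac It+O(t^{-2}).
$$

*The given orientation works if $\int_{\Sigma_0}\det_+(-k_0)<\mu$, in particular if $\operatorname{tr}k_0\ge0$. Conversely, if statement 2 holds for some orientation, then $\mu>0$.*

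**Remark 2.2.** Since $\int\rho_\infty\,dA_{h_\infty}=\mathfrak m$, the rates for $p$ and $\rho$ are attained by every non-vacuum solution. Statement 2 gives full expansions in powers of $1/t$. It also shows that the conformal class of $h_t$ converges.

### 2.3. The weight and the lag

In Minkowski space, the proper time $\omega$ from the origin satisfies $\nabla^2(\omega^2/2)=-g$. The weight $\mathfrak z=\omega\sqrt{\dot\omega^2-1}$ is then constant along unit timelike geodesics. If one only has $\nabla^2(\omega^2/2)\le-g$, then $\mathfrak z$ is non-increasing.

We obtain such a function in the past of any Cauchy surface with $k\ge1/s$, by setting $\omega=s-(\text{time separation to the surface})$. To make $\mathfrak z$ initially small, we push the surface as far to the future as its convexity allows. The minimum of $\omega$ on $\Sigma_0$ is then called the *lag* $L(s)$. The main task is to prove that $L(s)$ stays bounded as $s\to\infty$.

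An ABP argument first gives $L(s)=o(s)$. We then study the area and total mean curvature of the level sets of $\omega$. In their evolution, kinetic energy and pressure cancel to leading order. Because of this cancellation, a large lag would violate the isoperimetric inequality.

### 2.4. Organization of the paper

Sections 3 and 4 contain preliminaries and comparison estimates. Section 5 constructs the extremal convex surfaces and derives completeness, the starting point of the asymptotic analysis. Section 6 excludes collapse. The lag is estimated in Sections 7 and 8, and Section 9 concludes the proof.

## 3. Preliminaries

We write $d(x,y)$ for the time separation, which vanishes unless $y\in I^+(x)$. For a set $Z$, let $d(x,Z)=\sup_{y\in Z}d(x,y)$, and define $d(Z,x)$ similarly. By global hyperbolicity, $d$ is continuous and its positive values are realized by timelike geodesics. We set $\sigma=d(\Sigma_0,\cdot)$.

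By [7], we may write $M=\mathbb R\times\Sigma$ with time coordinate $\tau$, where the levels of $\tau$ are slices, $\Sigma_0=\{\tau=0\}$, and $\partial_\tau$ is timelike. Slices are then graphs $\tau=\varphi(y)$.

### 3.1. Curvature identities

In three dimensions the Einstein tensor determines the curvature. For an orthonormal frame $(n,e_1,e_2)$,
$$
g(R(e_1,e_2)e_2,e_1)=T(n,n),\qquad g(R(e_1,n)n,e_1)=T(e_2,e_2)\ge0 .\tag{3.1}
$$
Hence $\mathrm{Ric}(n,n)=\operatorname{tr}\Pi\ge0$, and a slice has Gauss curvature $\rho-\det k$. The Gauss–Bonnet theorem gives
$$
\int\det k\,dA=\mu+K,\qquad K:=\iint f\,(p^0-1)\,dp\,dA\ge0.\tag{3.2}
$$
Since $2(p^0-1)-|p|^2/p^0=(p^0-1)^2/p^0$, we have the cancellation
$$
0\le2K-\int\operatorname{tr}\Pi\,dA\le\mathfrak m\sup_{\operatorname{supp}f}(p^0-1)^2.\tag{3.3}
$$

Let $A$ be the area of a slice, $H=\int\operatorname{tr}k\,dA$, and $V$ the volume between $\Sigma_0$ and the slice. Under a variation with normal speed $N$,
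$$
V'=\int N,\qquad A'=\int N\operatorname{tr}k,\qquad H'=\int N\,(2\det k-\operatorname{tr}\Pi).\tag{3.4}
$$
The last formula follows from $(\operatorname{tr}k)'=\Delta N-N(|k|^2+\mathrm{Ric}(n,n))$.

### 3.2. Gaussian foliations

Suppose $g=-dt^2+h_t$. Take local orthonormal frames $e_a$ on the slices, parallel along $\partial_t$, and put $\alpha_a=g(\nabla_{e_a}e_1,e_2)$. The transition functions between such frames do not depend on $t$. Let $\perp$ denote rotation by a right angle. Then
$$
\partial_te=-ke,\qquad\partial_tk=-k^2-\operatorname{cof}\Pi,\qquad\partial_t\alpha=-k\alpha\pm j^\perp,\tag{3.5}
$$
where the last sign is fixed and plays no role. The function $f$ is constant along
$$
\dot y=\frac{p^ae_a}{p^0},\qquad\dot p=-kp-\frac{\alpha\cdot p}{p^0}\,p^\perp.\tag{3.6}
$$

**Lemma 3.1.** *Let $[t_0,t_1)\times\Sigma\subset M$ be the maximal Gaussian foliation by slices starting from a slice $S$.*

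(a) *If $t_1<\infty$, then $k$ is unbounded below.*

(b) *If $k\ge-\Lambda$ on $S$ and $p^0\le\Lambda$ on $\operatorname{supp}f|_S$, then $t_1-t_0>\delta$, where $\delta>0$ depends only on $\Lambda$ and $\|f\|_\infty$.*

*Proof.* Suppose $t_1<\infty$ and $k$ is bounded below. Since $\frac d{dt}|p|^2=-2k(p,p)$, the momenta are bounded, and so are the frame components of the curvature. By (3.5), $k$, $\alpha$, the frame and its inverse are bounded.

The Jacobi equation along particle trajectories now has bounded coefficients in the frame. This bounds the first derivatives of $f$. Differentiating (3.5) then bounds those of $(e,k,\alpha)$.

Let $m\ge2$ and suppose that all derivatives of order less than $m$ are bounded. Those of order $m$ satisfy a linear system of ordinary differential and transport equations with bounded coefficients and sources. Grönwall's lemma bounds them too.

Thus the solution extends smoothly to $t_1$, and beyond it by local existence. The extension is a development of the data on $S$, so it embeds in $M$. This contradiction proves (a).

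For (b), as long as $k\ge-\Lambda-1$ and $(\Lambda+1)(t-t_0)\le\frac12$, we have $p^0\le2\Lambda$ and $|\Pi|\le C\|f\|_\infty\Lambda^3$. By (3.5), the least eigenvalue of $k$ needs a definite time to fall from $-\Lambda$ to $-\Lambda-1$. ∎

### 3.3. Semiconvex functions

Let $u$ be a continuous function and $\Theta$ a continuous symmetric tensor. We write $\nabla^2u\ge\Theta$ if $(u\circ\gamma)''\ge\Theta(\dot\gamma,\dot\gamma)$ in distributions along every geodesic. We then call $u$ *semiconvex*, and *convex* if $\Theta=0$. The inequality is preserved by maxima and by locally uniform limits.

A *lower support* of $u$ at $x$ is a smooth function $w\le u$, defined near $x$, with $w(x)=u(x)$. If every point $x$ has a lower support with $\nabla^2w\ge\Theta$ at $x$, then $\nabla^2u\ge\Theta$.

One-variable convexity along geodesics shows that semiconvex functions are locally Lipschitz, with constants depending only on local bounds for $u$ and $\Theta$.

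**Lemma 3.2.** *Suppose $\nabla^2u\ge\Theta$. On compact sets there are smooth functions $u_\varepsilon\to u$, converging uniformly, with bounded gradients and $\nabla^2u_\varepsilon\ge\Theta-o(1)$.*

*If $X_\varepsilon\to X$ in $TM$, every limit point of $du_\varepsilon(X_\varepsilon)$ lies between the one-sided derivatives of $u$ along the geodesic with velocity $X$.*

*Proof.* Fix an auxiliary Riemannian metric and a radial mollifier $\varrho$. Set $u_\varepsilon(x)=\int u(\exp_x\varepsilon Y)\varrho(Y)\,dY$, where $\exp$ is the exponential map of $g$.

In a local auxiliary orthonormal frame, each map $x\mapsto\exp_x(\varepsilon Y)$ is $O(\varepsilon)$-close to the identity in $C^2$. It therefore sends geodesics of bounded speed to curves with acceleration $O(\varepsilon)$. Compare such a curve with its tangent geodesic. Since $u$ is Lipschitz, the second difference quotients of $u$ along the two differ by $O(\varepsilon)$ in the limit. Averaging in $Y$ gives the Hessian bound.

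The last assertion is the usual convergence of derivatives of uniformly semiconvex functions of one variable. ∎

In particular $u$ is semiconvex in charts. By Alexandrov's theorem, it has a second-order expansion almost everywhere.

Call a function $\omega$ *steep* if $\omega(y)-\omega(x)\ge d(x,y)$ whenever $y\in J^+(x)$. Suppose $\omega$ is steep and semiconcave. By Lemma 3.2, the level sets of $\omega_\varepsilon$ are spacelike, and
$$
N=|\nabla\omega_\varepsilon|^{-1}\le1+o(1),\qquad k=-N\nabla^2\omega_\varepsilon,\qquad1\le p^0=N\,d\omega_\varepsilon(\mathbf p)\quad(\mathbf p\in\mathcal P).\tag{3.7}
$$
An upper bound for the derivative of $\omega$ along a unit timelike geodesic thus gives an upper bound for its energy $p^0$ and a lower bound for the lapse $N$.

We only use levels inside a compact region $\omega^{-1}[r_1,r_2]$ which every inextendible causal curve crosses. These smoothed levels are slices.

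### 3.4. Tame families

Call a family of graphs *tame* if the functions $\varphi$ are uniformly bounded and uniformly semiconvex, and the covectors $d\tau-d\varphi$ are timelike with length bounded below. Convex combinations preserve tameness. The smoothed levels just described are tame. In a chart,
$$
k_{ij}=Q\,\partial_i\partial_j\varphi+Q_{ij},\tag{3.8}
$$
where $Q>0$ and $Q_{ij}$ are smooth functions of $(y,\varphi,\partial\varphi)$.

**Lemma 3.3.** *On a tame family of slices, $k$ is bounded below and $\int(|k|+|\det k|)\,dA$ is bounded. Moreover $A$ and $H$ are Lipschitz functions of $\varphi$ for the supremum norm.*

*Proof.* The Hessian of $\varphi$ for $h_0$ is bounded below and its trace has integral zero, so it is bounded in $L^1$. By (3.8), $k\ge-C$ and $\int|k|\le C$.

The normals are bounded, hence so is $K$. By (3.2), the non-negative function $\det(k+C)$ has bounded integral, which bounds $\int|\det k|$. For the last claim, apply (3.4) to the linear interpolation between two graphs. ∎

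We may therefore define $A$ and $H$ by continuity on uniform limits of tame sequences. If $k\ge-o(1)$ along a tame sequence, the negative parts of $\operatorname{tr}k$ and $\det k$ have integral $o(1)$.

## 4. Estimates for distance functions

**Lemma 4.1.** *Let $\gamma:[0,\ell]\to M$ be a future unit timelike geodesic. Suppose it meets a smooth spacelike surface $S$ orthogonally at $\gamma(\ell)$, where $k\ge c$. For each $\beta\in\mathbb R$ there is a smooth function $w\le d(\cdot,S)$ near $\gamma(0)$ such that, at $\gamma(0)$,*
$$
w=\ell,\qquad\nabla w=\dot\gamma,\qquad\nabla^2w\ge\Big(c\beta^2-\frac{(\beta-1)^2}\ell\Big)(g+dw^2).
$$
*If $\beta=0$, one can take $w\le d(\cdot,\gamma(\ell))$.*

*Proof.* Extend each $Y\perp\dot\gamma(0)$ by parallel transport, and let $\zeta$ be the affine function with $\zeta(0)=1$ and $\zeta(\ell)=\beta$. Choose a smooth family of timelike curves $\gamma_Y$ ending on $S$, with $\gamma_0=\gamma$ and variation field $\zeta Y$. If $\beta=0$, keep the endpoint fixed.

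Extended slightly to the past, these curves foliate a neighbourhood of $\gamma(0)$. Let $w$ be the remaining length along them.

The first variation gives $\nabla w=\dot\gamma$ at $\gamma(0)$. The unit tangent field $U$ of the curves satisfies $dw(U)=-1$, and differentiating this gives $\nabla^2w(\dot\gamma,\cdot)=0$ there. The second variation gives
$$
\nabla^2w(Y,Y)=\beta^2k(Y,Y)+\int_0^\ell\Big(\zeta^2g(R(Y,\dot\gamma)\dot\gamma,Y)-\dot\zeta^2|Y|^2\Big).
$$
The curvature term is non-negative by (3.1). ∎

Take $\beta=0$, and also reverse time. For every compact set $Z$ we obtain
$$
\nabla^2\big(\tfrac12d(\cdot,Z)^2\big)\ge-g,\qquad\nabla^2\big(\tfrac12d(Z,\cdot)^2\big)\ge-g,\tag{4.1}
$$
with lower supports, wherever the distances are positive. Where they vanish, $0$ is a lower support. A positive distance function has unit gradient wherever it is differentiable.

For a future causal geodesic $\gamma$ starting on $\Sigma_0$, let $E(\gamma)=-g(\dot\gamma(0),n)$.

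**Lemma 4.2.** *Let $v$ be continuous on $J^+(\Sigma_0)$. Suppose that at each point it has a lower support $w$ satisfying, at that point, $-1\le g(\nabla w,\nabla w)\le0$ and $\nabla^2w\ge-\theta g$ for some $\theta\in[0,1]$. Then*
$$
\operatorname{osc}_{\Sigma_0}v\le C_0,\qquad(v\circ\gamma)'\ge-C_0E(\gamma)\tag{4.2}
$$
*along every future causal geodesic from $\Sigma_0$. The constant $C_0$ depends only on $(h_0,k_0)$.*

*Proof.* Let $\Lambda=1+\max|k_0|$. On $\Sigma_0$, with $dw$ denoting the tangential differential,
$$
\operatorname{Hess}_{h_0}w=\nabla^2w+n(w)\,k_0\ge-\Lambda\sqrt{1+|dw|^2}.
$$
Let $r_0=\operatorname{diam}\Sigma_0+1$. Define $\psi$ by $\psi(0)=0$ and $\psi'(r)=\sinh(1+2\Lambda(r_0-r))$, so that $\psi''=-2\Lambda\sqrt{1+\psi'^2}$.

Fix $x\in\Sigma_0$, and suppose that $v(y)-v(x)-\psi(\operatorname{dist}(x,y))$ has a positive maximum at $y\in\Sigma_0$. The support at $y$ then has $|dw|\le\psi'$. Its second derivative along a minimizing geodesic from $x$, extended past $y$, is at most $\psi''$. This contradicts the Hessian bound.

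Hence $v|_{\Sigma_0}$ is $\psi'(0)$-Lipschitz, and the gradients of its supports on $\Sigma_0$ are bounded. This gives (4.2) at the initial point of $\gamma$. The bound persists because $v\circ\gamma$ is convex. ∎

If $\sigma(q)\ge1$, the lemma applies to $v=d(\cdot,q)^2/(2\sigma(q))$, whose maximum on $\Sigma_0$ is $\sigma(q)/2$. Integrating (4.2) along a maximizing geodesic from $\Sigma_0$ to $x$ gives
$$
d(x,q)^2\ge\sigma(q)^2-2C_0\,\sigma(q)\,(1+\sigma(x)),\qquad x\in J^+(\Sigma_0).\tag{4.3}
$$

## 5. Extremal convex surfaces

### 5.1. Admissible graphs

For $c\ge0$, let $\mathcal A_c$ be the set of functions $\varphi\ge0$ on $\Sigma$ which are locally the maximum of finitely many smooth functions, each of which either is $0$ or has a spacelike graph with $k\ge c$. Call one of these functions *active* at a point if it attains the maximum there.

The set $\mathcal A_c$ contains $0$ and is closed under maxima. By Lindelöf's property, it contains an increasing sequence $\varphi_i$ converging pointwise to $\sup\mathcal A_c$.

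A future causal curve can cross the graph of $\varphi\in\mathcal A_c$ only upwards, so the graph is a Cauchy surface. Set $D_\varphi=d(\cdot,\operatorname{graph}\varphi)$. By the reverse triangle inequality, $-D_\varphi$ is steep on $\{D_\varphi>0\}$.

**Lemma 5.1.** *Let $\varphi\in\mathcal A_c$ and $D=D_\varphi$.*

(a) *On $J^+(\Sigma_0)$, $D$ is convex and satisfies (4.2).*

(b) *If $c>0$, then $D\le1/c$ on $J^+(\Sigma_0)$. The function $\omega=1/c-D$ satisfies $\nabla^2(\omega^2/2)\le-g$ on $I^+(\Sigma_0)\cap\{D>0\}$.*

(c) *Every uniformly bounded subset of $\mathcal A_c$ is tame.*

*Proof.* Where $D=0$, use the support $0$. If $D(x)=\ell>0$, take a maximizing geodesic from $x$ to the graph, and an active function at its endpoint. The graph $S$ of that function lies below the graph of $\varphi$. Hence $d(\cdot,S)\le D$, and the geodesic is orthogonal to $S$.

If $x\in J^+(\Sigma_0)$, the endpoint is not on $\Sigma_0$, so $S$ has $k\ge c$. Lemma 4.1 with $\beta=1$ and Lemma 4.2 give (a).

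If $c>0$, the Raychaudhuri equation produces a focal point within distance $1/c$ to the past of $S$. Thus $D\le1/c$, strictly so on $I^+(\Sigma_0)$ by steepness. The choice $\beta=(1-c\ell)^{-1}$ gives $\nabla^2w\ge(g+dw^2)/\omega$, which proves (b).

For (c), let $\Lambda=1+\max|k_0|$. All active graphs have $k\ge-\Lambda$. At any point of $M$ where $D>0$, the support with $\beta=1$ therefore satisfies $\nabla^2e^{\Lambda w}\ge-\Lambda^2e^{\Lambda w}g$.

If the graphs lie in a fixed compact set, the functions $e^{\Lambda D}$ are locally uniformly bounded and semiconvex. So the functions $D$ are uniformly Lipschitz near that set. Since $d(\cdot,S)\le D$, the unit normal of an active graph $S$ is uniformly bounded at its contact point. Together with $k\ge-\Lambda$ and (3.8), this gives tameness. ∎

**Proposition 5.2.** *If the functions $D_\varphi$, $\varphi\in\mathcal A_0$, are uniformly bounded on $\Sigma_0$, then $\mathcal A_0$ is uniformly bounded.*

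*Proof.* We work in $J^+(\Sigma_0)$. Let $D_*=\lim D_{\varphi_i}$ and $C_1=\sup D_*+2$. Choose $C_2\ge C_1$ with $C_2|\nabla\tau|\ge1$ on $\{\tau\le1\}$, and set
$$
G=\max(D_*,\,C_1-C_2\tau).
$$
This function equals $C_1$ on $\Sigma_0$, is semiconvex in $I^+(\Sigma_0)$, and is convex for $\tau>1$. Moreover $-G$ is steep on $\{G>0\}$. By (4.2), its derivative along particle trajectories is uniformly bounded.

Let $a=\inf\{r>0:\{G\ge r\}\text{ is compact}\}$, so that $a\le C_1-2$. For $0<\delta\le1$, smooth $G$ on the compact set $\{a+\delta/8\le G\le a+\delta\}$, and consider the slice $S=\{G_\varepsilon=a+\delta/4\}$.

For small $\varepsilon$, (3.7) gives $p^0\le\Lambda$ and $k\ge-\Lambda$ on $S$, with $\Lambda$ independent of $\delta$. Indeed, for $\tau\le2$ we use the Lipschitz and semiconvexity bounds on the fixed compact set $\{G\le C_1-1,\ \tau\le2\}$. For $\tau\ge2$ we have $k\ge-o(1)$.

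Now fix $\delta$ as in Lemma 3.1(b), and let $S'$ be the Gaussian slice at time $\delta$ after $S$. By steepness, at each point of $S'$ either $G=0$ or $G<a-\delta/2$. Hence $\{G>\max(0,a-\delta/2)\}$ lies in the past of $S'$ and is relatively compact.

The definition of $a$ forces $a\le\delta/2$. So $\{G>0\}$ is relatively compact, and it contains the region below every graph $\varphi_i$. ∎

### 5.2. The hull

If $\mathcal A_c$ is uniformly bounded, then by tameness $\varphi_i$ converges uniformly to a semiconvex function $\varphi=\sup\mathcal A_c$. We call its graph the *hull* $\Sigma^c$.

**Proposition 5.3.** *Suppose $\mathcal A_c$ is uniformly bounded.*

(a) *If a smooth spacelike surface touches $\Sigma^c$ from the past, the least eigenvalue of its second fundamental form at the contact point is at most $c$.*

(b) *There is a tame sequence of slices converging uniformly to $\Sigma^c$ along which*
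$$
\int{\det}_+(k-c)\to0,\qquad\limsup\int{\det}_+(c-k)\le\int_{\Sigma_0\cap\Sigma^c}{\det}_+(c-k_0).
$$

*Proof.* (a) Suppose $\psi$ touches $\varphi$ from below at $y_0$ and has $k>c$ there. On a fixed small ball, and for small $\eta>0$, the graph of $\psi_\eta=\psi-\eta|y-y_0|^2+\eta^2$ is spacelike with $k\ge c$. Near the boundary of the ball, $\psi_\eta<\varphi$, so $\psi_\eta<\varphi_i$ there for large $i$. Replacing $\varphi_i$ by $\max(\varphi_i,\psi_\eta)$ in the ball gives an element of $\mathcal A_c$ which exceeds $\varphi$ at $y_0$. This is impossible.

(b) *Step 1: regularization.* Set
$$
\varphi^\varepsilon(x)=\min_y\Big(\varphi(y)+\frac{\operatorname{dist}_{h_0}(x,y)^2}{2\varepsilon}\Big).
$$
In a chart, write $\xi=x-y$ and $\frac12\operatorname{dist}^2=\mathcal G(y,\xi)$. Minimizers satisfy $|\xi|\le C\varepsilon$. We have
$$
\partial_y\mathcal G,\ \partial_y^2\mathcal G=O(|\xi|^2),\qquad\partial_y\partial_\xi\mathcal G=O(|\xi|),\qquad\partial_\xi^2\mathcal G=h_0+O(|\xi|).
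$$
For $|\xi|\le C\varepsilon$, the Hessian of $\mathcal G/\varepsilon$ is therefore at least
$$
(C\varepsilon)^{-1}|\delta\xi|^2-C\varepsilon|\delta y|^2.\tag{5.1}
$$
Thus $\varphi(y)+\mathcal G/\varepsilon+C|x|^2$ is jointly convex, and $\varphi^\varepsilon$ is semiconvex uniformly in $\varepsilon$. As a minimum of smooth functions, it also has Hessian at most $(1+C\varepsilon)h_0/\varepsilon$. Hence $\varphi^\varepsilon\in C^{1,1}$.

The minimizer $y(x)=\exp_x(-\varepsilon\operatorname{grad}\varphi^\varepsilon)$, computed with $h_0$, is Lipschitz with Jacobian at most $1+C\varepsilon$. The differential $d\varphi^\varepsilon(x)$ is within $O(\varepsilon)$ of a subgradient of $\varphi$ at $y(x)$. So the family $\varphi^\varepsilon$ is tame.

*Step 2: the first integral.* Let $\varphi^\varepsilon$ be twice differentiable at $x$, and let $y=y(x)$. The function $y'\mapsto\varphi^\varepsilon(y'+\xi)-\mathcal G(y',\xi)/\varepsilon$ touches $\varphi$ from below at $y$. Its 2-jet there differs by $O(\varepsilon)$ from that of $\varphi^\varepsilon$ at $x$.

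By (a) and (3.8), the least eigenvalue of $k^\varepsilon(x)$ is at most $c+C\varepsilon$. Hence $\det_+(k^\varepsilon-c)\le C\varepsilon|k^\varepsilon-c|$, whose integral tends to zero.

*Step 3: the second integral.* Let $y$ be a point where $\varphi$ has a second-order expansion.

If $\varphi(y)=0$, then $d\varphi=0$ and $\partial^2\varphi\ge0$ there, so $k\ge k_0$.

If $\varphi(y)>0$, then $k\ge c$. Indeed, a smooth function touching $\varphi$ strictly from above at $y$ touches $\varphi_i$ from above, after adding a small constant, at points tending to $y$. There we compare it with an active function.

Now suppose that $y=y(x)$ and that $\varphi^\varepsilon$ is twice differentiable at $x$. Let $B\le\partial^2\varphi(y)$ be the bounded matrix corresponding through (3.8) to the lower bound just found. Expand $\varphi^\varepsilon=\varphi(y(\cdot))+\mathcal G/\varepsilon$ at $x$. By (5.1),
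$$
\partial^2\varphi^\varepsilon(\delta x,\delta x)\ge\inf_{\delta y+\delta\xi=\delta x}\Big(B(\delta y,\delta y)+\frac{|\delta\xi|^2}{C\varepsilon}-C\varepsilon|\delta y|^2\Big)\ge B(\delta x,\delta x)-C\varepsilon|\delta x|^2.
$$
Consequently
$$
{\det}_+(c-k^\varepsilon(x))\le\mathbf 1_{\{\varphi(y)=0\}}\,{\det}_+(c-k_0(y))+C\varepsilon.
$$
When $\varphi(y)=0$, the area element at $x$ agrees with that of $h_0$ up to $O(\varepsilon)$.

The map $y(\cdot)$ is homotopic to the identity, hence onto, and its Jacobian is at most $1+C\varepsilon$. By the area formula, the points $x$ just treated fill $\Sigma$ up to area $O(\varepsilon)$. On the remaining set the integrand is bounded, because $k^\varepsilon\ge-C$. Since $\{\varphi=0\}$ is closed, the second estimate follows.

Finally, mollify each $\varphi^\varepsilon$. For fixed $\varepsilon$ the Hessians converge boundedly almost everywhere, so a diagonal sequence has the required properties. ∎

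### 5.3. Completeness

**Proposition 5.4.** *If $\mu>0$, then $M$ is causally geodesically complete in at least one time direction. It is future complete if $\int_{\Sigma_0}\det_+(-k_0)<\mu$.*

*Proof.* Suppose first that $\max_{\Sigma_0}D_\varphi$ is unbounded over $\mathcal A_0$. For a future causal geodesic from $\Sigma_0$, (4.2) gives
$$
D_\varphi(\gamma(\lambda))\ge\max_{\Sigma_0}D_\varphi-C_0-C_0E(\gamma)\lambda .
$$
On any bounded parameter interval, $\gamma$ therefore stays in the compact region below some admissible graph. So $M$ is future complete.

Otherwise, Propositions 5.2 and 5.3 apply with $c=0$. Since $\det k\le\det_+k+\det_+(-k)$, (3.2) yields $\mu\le\int_{\Sigma_0}\det_+(-k_0)$. This proves the second assertion.

In this second case, Proposition 5.3 also provides a slice with $\int\det_+k<\mu$. Apply the second assertion to that slice with time reversed. It shows that $M$ is past complete. ∎

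From now on, $\mu>0$ and $M$ is future complete.

## 6. Volume growth

### 6.1. The isoperimetric inequality

Let $\gamma_y$ be the future normal geodesic from $y\in\Sigma_0$. It maximizes the distance from $\Sigma_0$ up to its cut time $t_c(y)$, and we call it a *ray* if $t_c(y)=\infty$. Every point of $J^+(\Sigma_0)$ lies on a maximizing segment, so the sets $\{\sigma\le r\}\cap J^+(\Sigma_0)$ are compact. The cut locus is closed and has measure zero, and $\sigma$ is smooth off it in $I^+(\Sigma_0)$; see [29].

Let $\mathcal J(t,y)$ be the area Jacobian of $y\mapsto\gamma_y(t)$ for $t\le t_c(y)$, and $0$ afterwards. Choose $t_*>0$ with $\operatorname{tr}k_0\le2/t_*$. By the Raychaudhuri equation, $\mathcal J/(t+t_*)^2$ is non-increasing in $t$. Hence the following limit exists:
$$
\nu:=\lim_{t\to\infty}t^{-2}\int\mathcal J(t,y)\,dy,\qquad\operatorname{Vol}\{0<\sigma\le r\}=\Big(\frac\nu3+o(1)\Big)r^3.\tag{6.1}
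$$

**Lemma 6.1.** *For slices $S\subset\{\sigma\ge r\}$, uniformly as $r\to\infty$,*
$$
A\le(\nu+o(1))\max_S\sigma^2,\qquad A^{3/2}\le(3\sqrt\nu+o(1))\,V.
$$

*Proof.* Let $t(y)$ be the time at which $\gamma_y$ meets $S$, and put $m(y)=\mathcal J(t(y),y)/(t(y)+t_*)^2$. Where $m\neq0$, the time $t(y)$ is the value of $\sigma$ at the intersection point, so $t(y)\ge r$. Thus $\int m\le\nu+o(1)$.

The metric induced on a graph in Gaussian coordinates is at most $h_t$. Using also the monotonicity of $\mathcal J/(t+t_*)^2$, we get
$$
A\le\int m\,(t+t_*)^2,\qquad3V\ge\int m\,\big((t+t_*)^3-t_*^3\big).
$$
The first claim follows directly, and the second by Hölder's inequality. ∎

### 6.2. A concave time function

**Lemma 6.2.** *There is a steep concave function $b\ge\sigma$ on $I^+(\Sigma_0)$ with the following properties.*

(a) *$b\le C(1+\sigma)$, and $b=\sigma$ on every ray.*

(b) *The left derivative of $b\circ\gamma_y$ at $t\le t_c(y)$ is at most $1+o(1)$, uniformly as $t\to\infty$. Moreover $b/\sigma\to1$ as $\sigma\to\infty$.*

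*Proof.* On $\{0<\sigma<r\}$ put $b_r=r-d(\cdot,\{\sigma=r\})$. By the reverse triangle inequality, $b_r$ is steep, at least $\sigma$, and non-decreasing in $r$. It equals $\sigma$ on rays. By (4.3), $b_r\le2C_0(1+\sigma)$.

Let $b=\lim b_r$. By (4.1), $\nabla^2\big(b_r-b_r^2/(2r)\big)\le g/r$, so $b$ is concave.

The compact sets $\{t_c\ge t\}$ decrease to the set of initial points of rays. Hence $b(\gamma_y(2))-b(\gamma_y(1))\le1+o(1)$ on them as $t\to\infty$. Concavity along $\gamma_y$ gives (b). ∎

**Lemma 6.3.** *We have $\nu\ge\mu>0$.*

*Proof.* By concavity, the derivative of $b$ along particle trajectories is uniformly bounded in $\{\sigma\ge1\}$.

Fix $\eta>0$, and consider the levels of $b_\varepsilon$ between a large value $r_\eta$ and any $r>r_\eta$. By (3.7) and Lemma 6.2, for small $\varepsilon$ they satisfy $1-\eta\le N\le1+o(1)$, $k\ge-o(1)$ and $K\le C$. Equations (3.2)–(3.4) give
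$$
H'\ge2(1-\eta)(\mu+K)-2K-o(1)\ge2\mu-C\eta-o(1).
$$
They also give $A'\ge(1-\eta)H-o(1)$ and $V'\ge(1-\eta)A$.

Integrate three times and let $\varepsilon\to0$. We obtain $\liminf_{r\to\infty}r^{-3}\operatorname{Vol}\{b\le r\}\ge\mu/3-C\eta$. Since $\sigma\le b$, the claim follows. ∎

**Lemma 6.4.** *Let $s\to\infty$. Outside a subset of $\{s\le\sigma\le7s\}$ of volume $o(s^3)$, the function $b$ has a second-order expansion, $b=\sigma$, $|\nabla b|=1$, and*
$$
b\,\nabla^2b=-(g+db^2)+o(1)
$$
*in orthonormal frames whose timelike vector is $-\nabla b$.*

*Proof.* By dominated convergence, the points of this shell which are not on rays have volume $o(s^3)$. At almost every point on a ray, $b$ and $\sigma$ have the same second-order expansion, because they agree on a set of density one.

By (4.1), the levels of $\sigma$ have $k\le1/\sigma$ off the cut locus. Since $\operatorname{tr}k=\partial_t\log\mathcal J$,
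$$
\int_{\{s\le\sigma\le7s\}}\operatorname{tr}(I-\sigma k)\,dV\le(7s)^3\int\Big(\frac{\mathcal J(s,y)}{s^2}-\frac{\mathcal J(7s,y)}{(7s)^2}\Big)dy=o(s^3).
$$
As $I-\sigma k\ge0$, Chebyshev's inequality concludes the proof. ∎

## 7. The lag is sublinear

By Lemma 5.1(b), the graphs in $\mathcal A_{1/s}$ lie in the compact set $\{\sigma\le s\}\cap J^+(\Sigma_0)$. So the hull $\Sigma^{1/s}$ exists. Define
$$
L(s)=s-\max_{\Sigma^{1/s}}\sigma\ \ge0.
$$

**Proposition 7.1.** *$L(s)=o(s)$ as $s\to\infty$.*

*Proof.* Suppose $L(s)\ge\eta s$ along a sequence $s\to\infty$, with $\eta>0$. Replace $g$ by $s^{-2}g$, and rescale $d$, $\sigma$ and $b$ accordingly. The hull now corresponds to $c=1$ and lies in $\{\sigma\le1-\eta\}$.

Let $u$ be the time separation from the hull. On the shell $\Omega=\{1\le\sigma\le7\}$,
$$
\eta\le\sigma-1+\eta\le u\le\sigma,\qquad b=\sigma+o(1).\tag{7.1}
$$
Constants in this proof may depend on $\eta$. They do not depend on $s$, nor on the small parameter $\delta$ introduced in Step 2.

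*Step 1: an inequality for $u$.* Suppose $u$ has a second-order expansion at $x\in\Omega$. We claim that there is a unit vector $X\perp\nabla u$ with
$$
-\nabla^2u(X,X)\le\frac1{1+u}.\tag{7.2}
$$
Put $\ell=u(x)$. If the claim fails, there is a smooth surface $S$ through $x$, orthogonal to $\nabla u$, with $u\le\ell$ on $S$ and $k>1/(1+\ell)$ at $x$.

Apply Lemma 4.1 with $\beta=1+\ell$ to the maximizing geodesic from the hull to $x$. On the hull, $w\le d(\cdot,S)\le\ell$. So $\{w=\ell\}$ touches the hull from the past, with $k>(1+\ell)-\ell=1$. This contradicts Proposition 5.3(a).

*Step 2: the contact set.* Let $\phi=b^2/8-u$. By (7.1), $\phi\ge-\frac78-o(1)$ on $\partial\Omega$, while $\phi\le-1+o(1)$ on $\{\sigma=4\}$.

By (4.3), we can fix $R\ge1$ such that $d(x,q)\ge1$ for all $x\in\Omega$ and all $q\in\mathcal Q:=\{R\le\sigma\le2R\}$. By Lemma 6.3, $\operatorname{Vol}\mathcal Q\ge\mu$ for large $s$.

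Let $\mathcal C$ be the compact set of points which minimize
$$
\phi-\tfrac\delta2\,d(\cdot,q)^2
$$
over $\Omega$ for some $q\in\mathcal Q$. For small $\delta>0$, it lies in the interior of $\Omega$.

The three functions $b^2/8$, $-u$ and $-\frac\delta2d(\cdot,q)^2$ are semiconcave. Each is therefore differentiable at a minimum $x$ of their sum. Let $Y$ be the initial velocity of a maximizing geodesic $[0,1]\to M$ from $x$ to $q$. Then
$$
\tfrac b4\nabla b=\nabla u+\delta Y.\tag{7.3}
$$
By (4.1), $u^2/2$ is convex along this geodesic, so $u\,du(Y)\le2R^2$. Hence $Y$ and $\nabla b$ have bounded components in orthonormal frames with timelike vector $-\nabla u$. All bounds below refer to such frames.

*Step 3: the contact set has volume at least $\delta^3/C$.* Smooth $b$ and $u^2/2$ by Lemma 3.2. This defines $b_\varepsilon$, $u_\varepsilon$ and $\phi_\varepsilon=b_\varepsilon^2/8-u_\varepsilon$, with contact sets $\mathcal C_\varepsilon$.

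As $\varepsilon\to0$, these sets accumulate only on $\mathcal C$, where the gradients converge. On $\mathcal C_\varepsilon$, in frames adapted to $\nabla u_\varepsilon$, the vector $Y=\nabla\phi_\varepsilon/\delta$ is therefore bounded, and
$$
\nabla^2\phi_\varepsilon\le\tfrac14db_\varepsilon^2+\frac{g+du_\varepsilon^2}{u_\varepsilon}+o(1)\le C.
$$
Set $\Psi_t(x)=\exp_x(t\nabla\phi_\varepsilon/\delta)$. Then $\Psi_1(\mathcal C_\varepsilon)\supset\mathcal Q$.

Fix $x\in\mathcal C_\varepsilon$ and $0<t<1$. Put $q=\Psi_1(x)$, $\ell=d(x,q)$ and $d_t=d(\cdot,\Psi_t(x))$. The function $d_t$ is smooth near $x$, and $x'\mapsto\exp_{x'}\nabla(d_t^2/2)$ is constant there. Hence, at $x$,
$$
d\Psi_t=(d\exp_x)_{tY}\circ B_t,\qquad B_t=\frac t\delta\nabla^2\phi_\varepsilon-\nabla^2(d_t^2/2).
$$
By (4.1), $B_t\le C/\delta$ as a quadratic form.

For a lower bound, note that $d(\cdot,q)\ge d_t+(1-t)\ell$, with equality at $x$. So $\phi_\varepsilon/\delta-\frac12(d_t+(1-t)\ell)^2$ has a local minimum at $x$. The second derivative test gives $B_t\ge-(1-t)\,dd_t\otimes dd_t$.

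Thus $|\det B_t|\le C\delta^{-3}$. The Jacobian of $\exp_x$ at $tY$ is at most $1$, by the Raychaudhuri equation and the absence of conjugate points. Let $t\to1$. The area formula gives $\mu\le C\delta^{-3}\operatorname{Vol}\mathcal C_\varepsilon$. Letting $\varepsilon\to0$ proves the claim.

*Step 4: conclusion.* For fixed $\delta$ and large $s$, Step 3 provides a point $x\in\mathcal C$ at which Lemma 6.4 applies and $u$ has a second-order expansion.

Both $\nabla b$ and $\nabla u$ have unit length at $x$. So (7.3) gives $\sigma=b=4+O(\delta)$ and $\nabla b=\nabla u+O(\delta)$. Minimality and (4.1) give $\nabla^2\phi\ge-\delta g$. With $X$ as in (7.2), and using (7.1),
$$
-\delta\le\nabla^2\phi(X,X)\le-\frac14+\frac1{4+\eta}+O(\delta)+o(1).
$$
This is false for $\delta$ small and $s$ large. ∎

## 8. The lag is bounded

### 8.1. The monotone weight

Write $L=L(s)$, and set $\omega=s-d(\cdot,\Sigma^{1/s})$ in the region between $\Sigma_0$ and the hull. Parts (a) and (b) of Lemma 5.1 pass to the limit along $\varphi_i$. Thus $\omega$ is steep and concave, $\nabla^2(\omega^2/2)\le-g$, and $L\le\omega\le L+C_0$ on $\Sigma_0$.

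By Proposition 7.1, $L+C_0<s$ for large $s$. The hull is then disjoint from $\Sigma_0$.

**Lemma 8.1.** *Along every particle trajectory and every normal geodesic from $\Sigma_0$, until it reaches the hull,*
$$
\dot\omega^2\le1+\frac{C(1+L)^2}{\omega^2}.\tag{8.1}
$$
*The constant $C$ does not depend on $s$.*

*Proof.* Along the geodesic, $\psi=\omega^2/2$ satisfies $\ddot\psi\le1$ and $\dot\psi\ge0$. Hence
$$
\mathfrak z^2=\dot\psi^2-2\psi=\omega^2(\dot\omega^2-1)
$$
is non-increasing. Initially $\omega\le L+C_0$, and $\dot\omega\le C_0E(\gamma)$ by (4.2). The initial energies of these geodesics are bounded. ∎

### 8.2. The isoperimetric argument

**Proposition 8.2.** *$L(s)=O(1)$ as $s\to\infty$.*

*Proof.* Suppose $L\to\infty$ along a sequence. Replace $g$ by $L^{-2}g$. The quantities $\mu$, $\nu$, $K$ and $\int\operatorname{tr}\Pi$ are unchanged. The hull becomes $\{\omega=R\}$ with $R=s/L$, and $R\to\infty$ by Proposition 7.1. All constants below are uniform along the sequence.

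Steepness and (8.1), integrated along maximizing normal geodesics, give
$$
\sigma+1\le\omega\le\sigma+C.\tag{8.2}
$$

*Step 1: evolution of the level sets.* For $2\le r\le R$, let $V(r)$, $A(r)$ and $H(r)$ refer to $\{\omega=r\}$, as defined after Lemma 3.3. They are continuous up to $r=R$.

Smooth $\omega^2/2$ by Lemma 3.2. By (3.7) and (8.1), the smoothed levels satisfy, up to errors which vanish with $\varepsilon$,
$$
(1+Cr^{-2})^{-1}\le N\le1,\qquad p^0\le1+Cr^{-2},\qquad k\ge N/r.\tag{8.3}
$$
Moreover $N\to1$ almost everywhere in spacetime.

Insert these bounds into (3.2)–(3.4), integrate in $r$, and let $\varepsilon\to0$. The functions $V,A,H$ are Lipschitz, $H\ge0$, and almost everywhere
$$
V'=A,\qquad\frac H{1+Cr^{-2}}\le A'\le H,\qquad2\mu-\frac C{r^2}\le H'\le2\mu+\frac C{r^4}.\tag{8.4}
$$
The last inequality uses the cancellation (3.3). Indeed, $\int\operatorname{tr}\Pi\le2K\le Cr^{-2}$, and
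$$
H'\le2\mu+\Big(2K-\int\operatorname{tr}\Pi\Big)+Cr^{-2}\int\operatorname{tr}\Pi .
$$

We also need a sharper estimate of $H-A'=\int(1-N)\operatorname{tr}k$. Split $\operatorname{tr}k$ into $\operatorname{tr}k-2N/r$, which is at least $-o(1)$, and $2N/r$. The second part contributes nothing in the limit, since $N\to1$ almost everywhere. Therefore
$$
H-A'\le Cr^{-2}\,(H-2A/r).\tag{8.5}
$$

By (6.1) and (8.2), $V(4)\le C$. Then (8.4) gives $A(3)\le C$, and next $H\le C$ on $[2,3]$. Integrating (8.4) and then using (8.5), we obtain
$$
H=2\mu r+O(1),\quad A=\mu r^2+O(r),\quad V=\frac\mu3r^3+O(r^2),\quad0\le H-A'\le\frac C{r^2}.\tag{8.6}
$$
Comparing $V(R)$ with (6.1) by means of (8.2) shows that $\nu=\mu$.

Define the defect $Z=H^2-4\mu A$. By (8.4) and (8.6),
$$
Z'=2H(H'-2\mu)+4\mu(H-A')\le Cr^{-2}.
$$
Hence
$$
Z(R)-C/r\le Z(r)\le C.\tag{8.7}
$$

*Step 2: the defect is positive on the hull.* For $r$ larger than a fixed constant,
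$$
(\sqrt A)'\le\frac H{2\sqrt A}=\sqrt{\mu+\frac Z{4A}}\le\sqrt\mu+\frac C{r^2}.
$$
For each fixed large $r_0$, Lemma 6.1 and (8.2) give $A(r_0)\le(\mu+o(1))(r_0-1)^2$ as $L\to\infty$. Choose $r_0$ large, then $L$ large, and integrate. We get
$$
A(R)\le\mu\,(R-\tfrac12)^2.
$$
The hull does not meet $\Sigma_0$. So Proposition 5.3(b) gives $\limsup\int\det(k-1/R)\le0$ along its approximating slices. Expanding the determinant and using (3.2),
$$
\mu-\frac{H(R)}R+\frac{A(R)}{R^2}\le0.
$$
It follows that
$$
Z(R)\ge\Big(\mu R-\frac{A(R)}R\Big)^2\ge\frac{\mu^2}2.
$$

*Step 3: the contradiction.* By (8.7), $Z\ge\mu^2/4$ on $[r_1,R]$ for a fixed $r_1$. After increasing $r_1$, (8.6) gives
$$
A'-2\sqrt{\mu A}\ge\frac Z{H+2\sqrt{\mu A}}-\frac C{r^2}\ge\frac1{Cr}.
$$
The isoperimetric deficit $\mathcal I=3\sqrt\mu\,V-A^{3/2}$ therefore satisfies
$$
\mathcal I'=-\tfrac32\sqrt A\,\big(A'-2\sqrt{\mu A}\big)\le-1/C\qquad\text{on }[r_1,R].
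$$
Since $\mathcal I(r_1)\le C$ and $R\to\infty$, we have $\mathcal I(r_2)\le-1$ for a fixed large $r_2$.

In the original metric, $\sigma\to\infty$ on this level as $L\to\infty$. Lemma 6.1 with $\nu=\mu$ then gives $\mathcal I(r_2)\ge-o(1)$, a contradiction. ∎

## 9. Decay and smooth asymptotics

### 9.1. A global Gaussian foliation

Take $s$ large and $t_0=s-1$. By Proposition 8.2, the bounds (8.3) hold on the smoothed level $\{\omega_\varepsilon=t_0\}$ in the original metric. This gives a slice on which
$$
k\ge(t_0+\tfrac12)^{-1},\qquad|p|\le C/t_0\quad\text{on }\operatorname{supp}f,
$$
with $C$ independent of $t_0$. Start the Gaussian foliation from this slice at $t=t_0$.

As long as $k\ge(t+1)^{-1}$, equation (3.6) shows that $(t+1)|p|$ is non-increasing. Hence $|p|\le C/t$. Since $f$ is bounded and momentum space is two-dimensional, $|\Pi|\le Ct^{-4}$. By (3.5),
$$
I\le\partial_t(k^{-1})=I+k^{-1}(\operatorname{cof}\Pi)k^{-1}\le(1+Ct^{-2})I.
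$$
Therefore
$$
t-t_0\le k^{-1}\le t+\tfrac12+C/t_0 .
$$
For large $t_0$ this improves the assumed bound on $k$. By Lemma 3.1, the foliation exists for all $t\ge t_0$. It covers the future of its first slice, because each point there lies on a normal geodesic. Moreover $k=t^{-1}I+O(t^{-2})$.

### 9.2. Compactification

Introduce
$$
\vartheta=1/t,\qquad z=tp,\qquad\tilde e=te,\qquad\tilde\alpha=t\alpha,\qquad k=\vartheta I+\vartheta^2B,\qquad F(\vartheta,y,z)=f(t,y,p).
$$
With $p^0=\sqrt{1+\vartheta^2|z|^2}$, equations (3.5) become
$$
\partial_\vartheta\tilde e=B\tilde e,\qquad\partial_\vartheta B=B^2+\operatorname{cof}\int F\,\frac{z\otimes z}{p^0}\,dz,\qquad\partial_\vartheta\tilde\alpha=B\tilde\alpha\mp\int Fz^\perp dz.\tag{9.1}
$$
By (3.6), $F$ is constant along
$$
\frac{dy}{d\vartheta}=-\frac{z^a\tilde e_a}{p^0},\qquad\frac{dz}{d\vartheta}=Bz+\frac{\tilde\alpha\cdot z}{p^0}\,z^\perp.\tag{9.2}
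$$
This system is regular at $\vartheta=0$. We know that $B$, $F$ and the support of $F$ are bounded. By (9.1), so are $\tilde e$, its inverse and $\tilde\alpha$.

**Lemma 9.1.** *The first derivatives of $F$ in $(y,z)$ are bounded.*

*Proof.* Parametrize a particle trajectory $\gamma$ by proper time $\lambda$, with $\lambda=t_0$ on the first slice. Then $\lambda=t+O(1)$. Let $J$ be the Jacobi field, normal to $\gamma$, of a variation of trajectories, and put $W=\lambda J'-J$.

At time $t$ the variation is described by a vector $X$ tangent to the slice and by the intrinsic covariant variation $Dp$. The tangential part of $J$ is $X+O(t^{-2}|X|)$, and that of $J'$ is $Dp+p^0kX$. So the tangential part of $W$ is $(\lambda/t)Dz+O(|X|/t)$.

Since $\tilde e$, its inverse and $\tilde\alpha$ are bounded, $|J|/\lambda+|W|$ is uniformly equivalent to the coordinate norm $|\delta y|+|\delta z|$.

All particles at a given point have relative velocity $O(t^{-1})$, and $\rho=O(t^{-2})$. By (3.1), $R(\cdot,\dot\gamma)\dot\gamma=O(t^{-4})$. Hence
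$$
(J/\lambda)'=\lambda^{-2}W,\qquad|W'|=\lambda\,|R(J,\dot\gamma)\dot\gamma|\le C\lambda^{-2}\,|J|/\lambda .
$$
The coefficients are integrable. So the flow (9.2) and its inverse have bounded differentials on $\operatorname{supp}F$. ∎

### 9.3. Proof of Theorem 2.1

Differentiating (9.1) and using Lemma 9.1 bounds the first derivatives of $(\tilde e,B,\tilde\alpha)$. The induction in the proof of Lemma 3.1, applied to (9.1)–(9.2) on the bounded interval $0<\vartheta\le1/t_0$, then bounds all derivatives in $(y,z)$. The equations bound the derivatives in $\vartheta$.

Thus $\tilde e$, $B$ and $F$ extend smoothly to $\vartheta=0$, and $\tilde e$ remains a frame there. Let $\tilde h$ be the metric for which it is orthonormal. This proves statement 2, and the rates in statement 3 follow.

The Gauss curvature of $\tilde h(\vartheta)$ is $t^2\rho-\det(I+\vartheta B)$, which tends to $\rho_\infty-1$. In (3.2), $K\to0$ and the left side tends to the area of $h_\infty$. So this area equals $\mu$, which completes statement 3. The area computation uses only statement 2, so it also proves the converse.

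Future completeness and the criterion for the orientation are Proposition 5.4. Finally, the Gaussian slices are compact with $\operatorname{tr}k>0$. By Hawking's singularity theorem, every timelike geodesic is past incomplete. ∎
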